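# Subexponential-Time Optimization for the Bin Packing Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

Digitized counter-diabatic circuits were recently used to solve small random instances of the one-dimensional bin packing problem (1dBPP), without a guarantee on optimality or running time. Here we prove both kinds of guarantee with deterministic classical algorithms that take time $2^{o(n)}$ for $n$ items, with no restriction on the number of bins or of items per bin. We obtain a certified optimum in three settings: for every instance with integer capacity at most $n^{1+o(1)}$, for arbitrary weights at all but a vanishing fraction of capacities, and with high probability for smoothly distributed independent weights. For capacities up to $n\,\mathrm{polylog}\,n$, or exceptional fractions $1/\mathrm{polylog}\,n$, the time is $2^{O(n\log\log n/\sqrt{\log n})}$. On every instance we also find, in subexponential time, a packing with at most one bin more than the optimum. The main tool is an algorithm for integer programs with sparse columns, built on the recent refutation of the Exponential Time Hypothesis.

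## I. Introduction

The 1dBPP asks for the smallest number of bins of capacity $\mathcal C$ that hold $n$ weighted items. It models loading, cutting and scheduling tasks, and it is strongly NP-hard [1]. Adding items of weight $\mathcal C$ shows that it stays NP-hard for $\mathcal C\le n$.

Following Ref. [2], Xu *et al.* [3] treat it with a hybrid method. They sample the feasible contents of one bin from a sequence of Hamiltonians, and then combine the samples classically. Their counter-diabatic circuits recover almost all feasible contents, and the optimal bin count, on random instances with 10 and 12 items. This evidence is empirical. Full recovery also cannot scale in general, because a bin that fits $\alpha n$ items has at least $2^{\alpha n}$ feasible contents.

Among methods with guarantees, the classical exact bound is $2^n$ [4]. It has been lowered to $(2-\eta)^n$ for a fixed [5] or linear [6] number of bins, and in general under the asymptotic rank conjecture [7]. Quantum dynamic programming over subsets is also exponential, with bounds $1.728^n$ [8] and $1.70961^n$ [9] for set cover and related problems. Polynomial time gives $\mathrm{OPT}+O(\log \mathrm{OPT})$ bins [10], whereas any constant additive error is NP-hard [11]. Additive error one is achievable in time $2^{O(\mathrm{OPT}\log^2\mathrm{OPT})}$ [12]. Schemes that enlarge the bins by a factor $1+\varepsilon$ [13,14] are exponential in $1/\varepsilon$, so they do not beat $2^n$ for $\varepsilon<1/n$.

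The closest results follow the refutation of the Exponential Time Hypothesis [15,16]. Koana, Kumabe and Nederlof [17] and Chen, Mao and Zhang [18] solve set cover with small sets in subexponential time. This covers the 1dBPP when every bin holds $o(\log n)$ items. Standard dynamic programs are subexponential when there are $o(n)$ distinct weights, or $2^{o(n)}$ possible lists of bin loads. None of these bounds applies to an instance with many bins, many distinct weights and some crowded bins.

In this article we remove the restriction on the items per bin. We solve the problem with enlarged bins in subexponential time at precision $\varepsilon=o(1/n)$. This precision is decisive, since the optimum changes fewer than $n$ times as the capacity varies. It therefore gives exact answers for almost all capacities and for random weights (Theorem 2). A separate routine comes within one bin of the optimum on every instance (Theorem 1). We know of no earlier subexponential algorithm, classical or quantum, with these guarantees.

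Section II gives the encoding and the results we use. Section III develops the algorithms, Sec. IV proves their exactness, and Sec. V discusses their limits.

## II. Preliminaries

### A. Classical formulation

The input consists of positive integers $\omega_1,\dots,\omega_n\le\mathcal C$. The load of a set $X$ of items is $\omega(X)=\sum_{i\in X}\omega_i$.

We will vary the capacity. For any $c>0$, call a bin *admissible at $c$* if it holds a single item or has load at most $c$. Let $\mathrm{OPT}(c)$ be the least number of such bins that hold all items. This function is nonincreasing, and $\mathrm{OPT}=\mathrm{OPT}(\mathcal C)$ is the usual optimum.

Logarithms are binary, and factors polynomial in the input length are omitted from running times. Size parameters are assumed large, since bounded instances can be solved by enumeration. We write

$$
F(\mu,\rho)=\frac{\mu\log(\rho\log\mu)}{\sqrt{\log\mu}}. \tag{1}
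$$

### B. Merge encoding

Instead of listing the contents of a bin, we build them by merging two bundles at a time. This is the one-cut model of Dyckhoff [19] run backwards. Merging is also used in Ref. [14].

Fix a finite set $V$ of positive rational *labels* whose maximum $v_{\max}$ is at least every weight. Let $\lceil a\rceil_V$ be the least label that is at least $a$. Item $i$ starts as a bundle with label $\lceil\omega_i\rceil_V$. There are two operations:

- A *merge* replaces two bundles with labels $u,v$, where $u+v\le v_{\max}$, by their union with label $\lceil u+v\rceil_V$.
- A *closing* removes a bundle and makes it a bin.

A *run* is a sequence of operations that leaves no bundle. A label always bounds the load of its bundle, so a run gives a packing with loads at most $v_{\max}$.

Define a matrix $A$ with one row per label and an additional row $0$. Its columns are

$$
e_u+e_v-e_{\lceil u+v\rceil_V}\ \ \text{(merge)},\qquad e_v+e_0\ \ \text{(closing)}. \tag{2}
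$$

Let $b_v$ be the number of items with label $v$, and put $b_0=m$. We write $|\cdot|$ for the $\ell_1$ norm of a vector.

**Lemma 1.** *A nonnegative integer vector $x$ satisfies $Ax=b$ if and only if it counts the operations of a run with $m$ closings. In that case $|x|$ is the number of items, and a run can be recovered in polynomial time.*

*Proof.* Row $v$ says that the number of bundles of label $v$ consumed equals the number initially present or produced. Row $0$ counts closings. Every run therefore gives a solution.

Conversely, given $x$, perform its merges in increasing order of output label, and then its closings. An output label exceeds both input labels. Hence all bundles of label $v$ exist before any of them is needed, and row $v$ says that there are exactly enough.

Finally, the entries of each column in the label rows sum to $1$. Thus $|x|=\sum_{v\in V}b_v$. ∎

### C. Results used

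We use three results as black boxes. All are deterministic.

**Fact 1** ([17], Theorem 2.2, derived from [15,16]). Consider constraints on $N$ Boolean variables. Suppose each reads at most $N^{9/10}$ variables and can be evaluated in time $N^{O(1)}$, and their arities sum to $O(N)$. Then satisfiability can be decided in time $2^{O(N/\sqrt{\log N})}$.

**Fact 2** ([17], Lemma 3.1). Let $\mathcal S$ be a downward-closed family of subsets of $U$, and let $\mathcal S_{\le\ell}$ consist of its members of size at most $\ell$. Suppose $|\mathcal S_{\le\ell}|<d^{\ell}$, with $\ell$ a positive integer and $d\ge1$, and suppose membership in $\mathcal S_{\le\ell}$ can be tested in time $\tau$. Then in time $\tau d^{2\ell}|U|^{O(1)}$ one can list fewer than $d^\ell$ subsets of $U$, called *containers*. Each has size less than $2\ell d$, and every member of $\mathcal S$ lies in one of them.

**Fact 3.** For a family of sets of size at most $k$ on $N$ elements, the minimum size of a cover can be computed

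- (a) in time $2^{O(N\eta\log(1/\eta))}$ if $\eta=k/\sqrt{\log N}\le1/3$ ([17], Theorem 1.1);
- (b) in time $2^{o(N)}$ if $k=k(N)=o(\log N)$ ([18], Theorem 1.3(ii)).

Solutions can be recovered at polynomial extra cost. In Fact 1, fix the variables one at a time with unary constraints. In Fact 3, repeatedly select a set such that deleting its elements lowers the optimum by one. A smaller universe can always be padded to $N$ elements with singletons.

## III. Subexponential algorithms for 1dBPP

We first solve integer programs of the form in Lemma 1, and then give three packing routines.

### A. Integer programs with sparse columns

With $R$ rows and columns of bounded norm, the algorithm of Jansen and Rohwedder [20] takes time $2^{O(R)}$. The following bound is subexponential in $\min(n,R)$ whenever $\log\rho=o(\sqrt{\log\mu})$.

**Proposition 1.** *Let $A$ be an integer matrix with $R$ rows and at most $2R^2$ columns, each of $\ell_1$ norm at most $3$. Put*

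$$
\mu=\min(n,R),\qquad \rho=\max(n,R)/\mu,
$$

*and assume $\log\rho\le2\sqrt{\log\mu}$. In time $2^{O(F(\mu,\rho))}$ one can find a nonnegative integer vector $x$ with $Ax=b$ and $|x|\le n$, or report that none exists.*

The proof extends the canonical-solution method of Refs. [17,18] from set systems to signed columns with multiplicities. The support bound in Step I uses the counting idea of Eisenbrand and Shmonin [21].

*Proof.* Put $\gamma=\log(\rho\log\mu)$, so that $\gamma=O(\sqrt{\log\mu})$.

*Step I: a canonical solution.* The *signature* of a nonnegative integer vector $x$ is the pair $(Ax,|x|)$. Call $x$ *canonical* if it is lexicographically least among such vectors with its signature. If a solution exists, then so does a canonical solution $x^*$.

If $x$ is canonical, so is every integer vector $y$ with $0\le y\le x$. Otherwise, take a lexicographically smaller $y'\ge0$ with the signature of $y$. Then $x-y+y'$ is nonnegative, has the signature of $x$, and precedes $x$.

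Let $\mathcal S$ be the family of column sets whose indicator vectors are canonical. It is downward closed and contains $\operatorname{supp}x^*$. Its members have distinct signatures. Splitting into positive and negative parts shows that at most $\binom{2R+3t}{3t}$ vectors of $\mathbb Z^R$ have norm at most $3t$. Therefore

$$
|\mathcal S_{\le t}|\le\#\{\text{signatures with }|x|\le t\}\le(t+1)\binom{2R+3t}{3t}. \tag{3}
$$

Take $t=|\operatorname{supp}x^*|$ and $a=t/R$. All $2^t$ subsets of the support lie in $\mathcal S_{\le t}$. Using $t+1\le(1+a)^R$ and $\binom{2R+3t}{2R}\le[e(1+3a/2)]^{2R}$, we get

$$
2^a\le e^2(1+a)(1+3a/2)^2 .
$$

This fails for all $a\ge20$. Since also $t\le n$,

$$
|\operatorname{supp}x^*|\le20\mu. \tag{4}
$$

*Step II: few candidate columns.* Set $\ell=\lceil\mu/\sqrt{\log\mu}\,\rceil\le R$ and $d=(6R/\ell)^3$. Then $\log d=O(\gamma)$. At $t=\ell$, the right side of Eq. (3) is at most

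$$
2^\ell\left(\frac{5eR}{3\ell}\right)^{3\ell}<d^\ell .
$$

We tabulate the canonical vector $K(z,t)$ of every signature $(z,t)$ with $t\le\ell$. Start from $K(0,0)=0$ and use

$$
K(z,t)=\operatorname{lexmin}_j\,\{K(z-A_j,t-1)+e_j\},
$$

where $A_j$ is column $j$ and only existing signatures are considered. The recurrence is correct because removing one unit from a canonical vector leaves a canonical vector. The table takes time $d^\ell\mu^{O(1)}$ and decides membership in $\mathcal S_{\le\ell}$.

Fact 2 now lists the containers in time $2^{O(\ell\gamma)}=2^{O(F(\mu,\rho))}$. One of them contains $\operatorname{supp}x^*$, and each has size

$$
D<2\ell d\le\mu\,2^{O(\gamma)}. \tag{5}
$$

*Step III: solving within a container.* Appendix A reduces the search within one container, subject to Eq. (4), to $2^{\mu^{1/2+o(1)}}$ instances of Fact 1 with $N=\Theta(\mu\gamma)$ variables. Each takes time $2^{O(\mu\gamma/\sqrt{\log\mu})}$. Multiplying by the numbers of instances and containers gives the claim. ∎

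For example, take $V=\{1,\dots,\mathcal C\}$, so that no rounding occurs, and try $m=1,\dots,n$ in Lemma 1. If $\mathcal C\le n\le\mathcal C\,\mathrm{polylog}\,\mathcal C$, this solves the 1dBPP exactly in time $2^{O(\mathcal C\log\log\mathcal C/\sqrt{\log\mathcal C})}$.

### B. The packing routine and its variants

Let $L=L(n)\ge2$ be an integer, computable in polynomial time, with $L=n^{o(1)}$. Put

$$
\varepsilon=\frac1{nL}.
$$

For rational $c>0$, the *relaxed task at $c$* is to pack all items into at most $\mathrm{OPT}(c)$ bins that are admissible at $(1+\varepsilon)c$. An item heavier than $c$ is alone in every packing at $c$. We give each such item its own bin and work with the rest.

The first two routines use the labels

$$
V=\{v_0(1+\delta)^j: j=0,1,\dots\}\cap(0,(1+\varepsilon)c], \tag{6}
$$

where $v_0=\varepsilon c/(4n)$, $\delta=\varepsilon/(8h)$ and $h=\lceil\log n\rceil+1$. Then $n\le|V|=O(nL\log^2n)$, and the labels have polynomial bit length. Rounding $a$ up in the untruncated geometric grid gives at most $(1+\delta)\max(a,v_0)$. Moreover,

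$$
(1+\delta)^h(c+nv_0)\le e^{3\varepsilon/8}c\le(1+\varepsilon)c. \tag{7}
$$

#### 1. Merge routine

**Proposition 2.** *If $\log L\le\sqrt{\log n}$, the relaxed task can be solved in time $2^{O(F(n,L))}$.*

*Proof.* Take an optimal packing at $c$. Merge the items of each bin along a binary tree of depth at most $\lceil\log n\rceil$, rounding up in the untruncated grid. Raising the weights below $v_0$ to $v_0$ adds at most $nv_0$ to a load. Each item then undergoes at most $h$ roundings, each by a factor of at most $1+\delta$. By Eq. (7), all resulting labels lie in $V$. So there is a run with the optimal number of closings.

Apply Proposition 1 to the program of Lemma 1 for each $m\le n$, and keep the least feasible $m$. Here $R=|V|+1$, $\mu=n$ and $\rho=O(L\log^2n)$. The hypothesis on $\rho$ holds, and $F(n,\rho)=O(F(n,L))$. The recovered bins have load at most $v_{\max}\le(1+\varepsilon)c$. ∎

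#### 2. Piece routine

The next variant reaches finer precision, without an explicit rate.

**Proposition 3.** *For every $L=n^{o(1)}$ as above, the relaxed task can be solved in time $2^{o(n)}$.*

*Proof.* Let $s=\lceil\sqrt{\log n\cdot\log(L\log n)}\,\rceil$. Then $s=o(\log n)$ and $\log(L\log n)=o(s)$. Enumerate all multisets $\{u_1,\dots,u_p\}$ of labels with $p\le2n/s$. Their number is

$$
\binom{|V|+\lfloor2n/s\rfloor}{\lfloor2n/s\rfloor}=2^{O((n/s)\log(L\log n))}=2^{o(n)}.
$$

For each multiset, make two computations.

1. Pack the numbers $u_j$ into the least number $m_0$ of bins of capacity $(1+\varepsilon)c$. Dynamic programming over subsets takes time $2^{O(p)}$.
2. Form a set cover instance on the items and $p$ tokens $t_1,\dots,t_p$. Include every item set $X$ with at most $s$ items and $\omega(X)\le c$. For each such $X$, possibly empty, also include $X\cup\{t_j\}$ whenever $\omega(X)\le u_j$. There are $2^{O(\log^2n)}$ sets. Fact 3(b) with $N=2n$ finds a minimum cover, of size $\kappa$, in time $2^{o(n)}$.

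For each token $t_j$, select one set of the cover that contains it, and put its items in the place of $u_j$. The selected sets are distinct, since no set has two tokens. Each of the other $\kappa-p$ sets becomes a bin. After deleting repeated items, we have at most $m_0+\kappa-p$ bins of load at most $(1+\varepsilon)c$. Return the best packing over all multisets.

To bound its size, take an optimal packing at $c$ with $m_1$ bins of more than $s$ items and $m_2$ other bins. Cut each bin with $k>s$ items into $\lceil k/s\rceil\le2k/s$ pieces of at most $s$ items. Round the load of each piece up to a label. By Eq. (7), the rounded pieces of one bin sum to at most $(1+\varepsilon)c$. The resulting multiset is among those enumerated. For it, $m_0\le m_1$ and $\kappa\le p+m_2$, so at most $m_1+m_2$ bins are returned. ∎

#### 3. One-extra-bin routine

The third variant leaves the capacity unchanged. It combines linear grouping [22] with a separation of the crowded bins.

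**Theorem 1.** *For every instance, a feasible packing with at most $\mathrm{OPT}+1$ bins can be found deterministically in time*

$$
2^{O\left(n\log\log n/(\log n)^{1/6}\right)}.
$$

*Proof.* Let $g=\lceil(\log n)^{1/6}\rceil$. Call an item *small* if its weight is at most $\mathcal C/g$, and *large* otherwise. Sort the small items by decreasing weight and split them into consecutive groups $G_1,G_2,\dots$ of $g$ items, the last possibly shorter.

Put $G_1$ in one bin. For $j\ge2$, raise every weight in $G_j$ to the maximum of that group. Let $I'$ consist of these rounded items and the large items. Each rounded item of $G_j$ fits in the place of a distinct original item of $G_{j-1}$. Hence $I'$ needs at most $\mathrm{OPT}$ bins, and it suffices to solve $I'$ exactly.

Treat the items within each rounded group as identical. Let $\mathcal H$ be the family of sub-multisets of $I'$ with at most $n/g$ large items. It is downward closed, and

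$$
|\mathcal H|\le(eg)^{n/g}(g+1)^{n/g}=2^{O(n\log g/g)}.
$$

Compute an optimal packing of every $H\in\mathcal H$ by dynamic programming, removing one feasible bin at a time. This takes time $|\mathcal H|^2$.

For each $H$, also pack $I'\setminus H$ into the fewest feasible bins of at most $g^2$ items each. This is a set cover problem with $n^{O(g^2)}$ sets. Fact 3(a) applies with $N=n$ and $\eta=\Theta(1/g)$, and takes time $2^{O(n\log g/g)}$. Return the best combination of the two packings.

In an optimal packing of $I'$, at most $n/g^2$ bins hold more than $g^2$ items. Each holds fewer than $g$ large items, so their union belongs to $\mathcal H$. For this choice of $H$, the combination is optimal. ∎

## IV. Exactness guarantees

Two calls to the relaxed task give a feasible packing and a lower bound.

> **Algorithm 1: Certified packing**
>
> 1. Solve the relaxed task at $\mathcal C$, obtaining $m_-$ bins.
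> 2. If $\mathcal C<nL$, return this packing and the bound $m_-$.
> 3. Otherwise solve the relaxed task at $\mathcal C/(1+\varepsilon)$, obtaining $m_+$ bins. Return this packing and the bound $m_-$.

The output is *certified* if the packing has exactly $m_-$ bins.

**Theorem 2.** *Algorithm 1 always returns a feasible packing and a lower bound on $\mathrm{OPT}$, so a certified output is optimal. It runs in time $2^{o(n)}$ for $L=n^{o(1)}$, and can be run in time $2^{O(F(n,L))}$ for $\log L\le\sqrt{\log n}$. The output is certified in the following cases.*

1. *Always, if $\mathcal C<nL$.*
2. *For any fixed weights and any integer $\mathcal C_0\ge\max_i\omega_i$, at all but a fraction $6/L$ of the integer capacities in $[\mathcal C_0,2\mathcal C_0]$.*
3. *With probability at least $1-4\phi/L$, if $\mathcal C$ is arbitrary, the weights are independent, and the laws of $\omega_i$ and $\omega_i+1$ are within total variation distance $\phi/\mathcal C$ for each $i$.*

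For a unimodal law, the distance in case 3 equals the largest point mass. A uniform law on $\mathcal C/\phi$ consecutive integers therefore qualifies.

*Proof.* The running times follow from Propositions 2 and 3. The definition of the relaxed task gives $m_-\le\mathrm{OPT}$.

*Case 1.* If $\mathcal C<nL$, then $(1+\varepsilon)\mathcal C<\mathcal C+1$. Loads are integers, so the first packing is feasible and certified.

If $\mathcal C\ge nL$, the second packing is admissible at $\mathcal C$ and hence feasible. In addition,

$$
\mathrm{OPT}\big((1+\varepsilon)\mathcal C\big)\le m_-\le\mathrm{OPT}\le m_+\le\mathrm{OPT}\big(\mathcal C/(1+\varepsilon)\big). \tag{8}
$$

Certification can fail only when the two ends of Eq. (8) differ.

*Case 2.* By case 1 we may assume $2\mathcal C_0\ge nL$. The function $\mathrm{OPT}(c)$ is monotone with values in $\{1,\dots,n\}$, so it has fewer than $n$ jumps. Failure at $\mathcal C$ requires a jump point $c^*$ with $|\ln\mathcal C-\ln c^*|\le\varepsilon$. For one jump, the capacities $\mathcal C\le2\mathcal C_0$ with this property form an interval of length at most $4\varepsilon\mathcal C_0$. The failing fraction is thus at most

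$$
\frac{n(4\varepsilon\mathcal C_0+1)}{\mathcal C_0}\le\frac4L+\frac2L .
$$

*Case 3.* We may assume $\mathcal C\ge nL$. Then $\Delta=\lceil3\varepsilon\mathcal C\rceil\le4\varepsilon\mathcal C$. Let $G(\omega)$ be the optimum at capacity $(1+\varepsilon)\mathcal C$, as a function of the weight vector. It is nondecreasing in every weight. Changing one weight changes it by at most one, because that item can be moved to its own bin.

By scaling, the right end of Eq. (8) is $G((1+\varepsilon)^2\omega)$. Since $(1+\varepsilon)^2\omega_i\le\omega_i+\Delta$, it is at most $G(\omega+\Delta\mathbf 1)$. The difference $G(\omega+\Delta\mathbf 1)-G(\omega)$ is a nonnegative integer, and it is positive upon failure. Hence

$$
\Pr[\text{failure}]\le\mathbb E\,G(\omega+\Delta\mathbf 1)-\mathbb E\,G(\omega). \tag{9}
$$

By the triangle inequality, the laws of $\omega_i$ and $\omega_i+\Delta$ are within distance $\Delta\phi/\mathcal C\le4\varepsilon\phi$. Couple these laws optimally, independently for each $i$. The coupled vectors differ in at most $4n\varepsilon\phi$ coordinates on average. So the right side of Eq. (9) is at most $4n\varepsilon\phi=4\phi/L$. ∎

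Table I compares the guarantees. Its explicit exact bound is Theorem 2 with $L=\lceil(\log n)^a\rceil$ for a fixed $a>0$.

**Table I.** Guarantees for the 1dBPP.

| Method | Instances | Bins | Time |
|---|---|---|---|
| Counter-diabatic sampling [3] | tested at $n=10,12$ | no guarantee | no bound |
| Inclusion–exclusion [4] | all | OPT | $2^n$ |
| Set cover [18] | $o(\log n)$ items per bin | OPT | $2^{o(n)}$ |
| Additive scheme [12] | all | $\le\mathrm{OPT}+1$ | $2^{O(\mathrm{OPT}\log^2\mathrm{OPT})}$ |
| Theorem 1 | all | $\le\mathrm{OPT}+1$ | $2^{O(n\log\log n/(\log n)^{1/6})}$ |
| Theorem 2 | $\mathcal C\le n^{1+o(1)}$ | OPT | $2^{o(n)}$ |
| Theorem 2 | $\mathcal C\le n\,\mathrm{polylog}\,n$, almost all $\mathcal C$, or random weights | OPT | $2^{O(n\log\log n/\sqrt{\log n})}$ |

## V. Discussion and conclusion

Optimal packings can be found without sampling all feasible contents of a bin. Pairwise merges describe a packing by $n$ operations on a near-linear number of labels, however crowded the bins are. Running both of our algorithms gives, in time $2^{o(n)}$, a packing that is always within one bin of the optimum and is certified optimal in the cases of Theorem 2.

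This sets a benchmark for quantum methods. On independent weights drawn uniformly from a fixed fraction of the capacity range, a quantum algorithm with exponential running time has no asymptotic advantage, whatever its base.

The results have three limits. First, they rely on Facts 1–3, which come from recent preprints. Second, they are asymptotic and classical. We report no simulations and claim no gain at the sizes run on hardware in Ref. [3]. Third, they do not improve the worst-case time for finding the exact optimum at arbitrary capacity.

The next question is whether every capacity $\mathcal C=n^{O(1)}$ admits an exact subexponential algorithm. The piece routine needs $\log(\mathcal C/n)\ll s\ll\log n$, and no such $s$ exists once $\mathcal C\ge n^{1+\Omega(1)}$.

## Appendix A: Details of the Boolean encoding

We complete Step III of Proposition 1. The block layout follows Lemma 4.5 of Ref. [17]. Here the blocks exchange sparse signed vectors, which allows a row or column to be used many times.

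Fix a container with $D$ columns. By Eq. (5) and the hypothesis on $\rho$, each of $D$, $R$ and $n$ is at most $\mu^{1+o(1)}$.

*Blocks.* Put $B=\lceil\mu^{1/4}\rceil$. Split the columns into blocks $J_1,\dots,J_B$ of size at most $\lceil D/B\rceil$. The *degree* of a row is the number of column blocks with a nonzero entry in it. Each degree is at most $B$, and the degrees sum to at most $3D$.

Scan the rows, starting a new block whenever the total degree of the current one exceeds $3D/B$. This gives row blocks $I_1,\dots,I_B$, some possibly empty, each of total degree at most $3D/B+B$.

*Parts.* For $x$ supported in the container, let $x^{p}$ be its restriction to $J_p$. Let $y^{pq}$ be the restriction of $Ax^{p}$ to those rows of $I_q$ in which $J_p$ has a nonzero entry. Call these $B+B^2$ vectors the *parts* of $x$.

Part $i$ has a known length $r_i$, a support size $t_i$ and a norm $\nu_i$. Columns have norm at most $3$. So if $|x|\le n$ and $x$ obeys Eq. (4), then

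$$
\sum_i r_i\le4D,\qquad\sum_it_i\le80\mu,\qquad\sum_i\nu_i\le4n. \tag{A1}
$$

Enumerate all choices of $(t_i,\nu_i)$ with $t_i\le\min(r_i,\nu_i)$ that satisfy Eq. (A1) and give the $x^p$ total norm at most $n$. There are at most $(4n+1)^{2(B+B^2)}=2^{\mu^{1/2+o(1)}}$ choices.

*Variables.* A part is determined by its signs, its support, and the set of partial sums of the absolute values of its nonzero entries. It can therefore be written with

$$
\left\lceil\log\left[2^{t_i}\binom{r_i}{t_i}\binom{\nu_i}{t_i}\right]\right\rceil \tag{A2}
$$

bits, and decoded in polynomial time by lexicographic ranking of subsets. Vandermonde's identity and Eq. (A1) give

$$
\prod_i\binom{r_i}{t_i}\le\binom{4D+80\mu}{80\mu},\qquad
\prod_i\binom{\nu_i}{t_i}\le\binom{4n+80\mu}{80\mu}.
$$

Both bounds are $2^{O(\mu\gamma)}$, because $D$ and $n$ are at most $\mu2^{O(\gamma)}$. Signs and ceilings add at most $80\mu+B+B^2$ bits. The total is $O(\mu\gamma)$, and we pad with unused variables to $N=\Theta(\mu\gamma)$, with $N\ge\mu$.

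*Constraints.* There are two kinds, and both reject invalid codes.

- For each $p$, one constraint reads $x^p$ and all $y^{pq}$. It checks that $x^p$ is nonnegative with the chosen norm, and that the $y^{pq}$ are the restrictions of $Ax^p$.
- For each $q$, one constraint reads all $y^{pq}$. It checks that their sum, with missing entries taken as zero, equals $b$ on $I_q$.

A constraint that reads no bits is checked directly. Every satisfying assignment gives $x\ge0$ with $Ax=b$ and $|x|\le n$. Conversely, for the right container and the right choice of $(t_i,\nu_i)$, the parts of $x^*$ satisfy all constraints.

*Arities.* Every bit is read by at most two constraints, so the arities sum to at most $2N$. Since $t_i\le r_i$, Eq. (A2) is at most $r_i(2+\log 4n)+1$. A constraint reads at most $B+1$ parts, of total length at most $4\lceil D/B\rceil+B$. Its arity is therefore at most $\mu^{3/4+o(1)}\le N^{9/10}$. Each constraint can be evaluated in time $N^{O(1)}$, so Fact 1 applies. ∎
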